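\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathbb R}
\renewcommand{\SS}{\mathbb S}

\title{Perelman's entropy through the tip of a cone\\ Existence and uniqueness of Ricci flows coming out of almost Euclidean cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first prove that every complete Ricci flow coming out of a cone of dimension at least four has, at each time, exactly the $\nu$-functional of the cone. No curvature sign, type III bound or self-similarity is assumed. The same holds in dimension three, outside one explicit range of links.

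We then show, in every dimension at least three, that a cone whose $\nu$-functional is close to zero admits exactly one Ricci flow, and that this flow is a gradient expanding soliton on Euclidean space. Nothing else is required of the link, which can be far from the round sphere in the Gromov--Hausdorff distance.
\end{abstract}

\tableofcontents

\section{Introduction}

To continue a Ricci flow past a conical singularity, one needs a flow whose initial datum is a cone. Such flows need not be unique \cite{AK} or self-similar \cite{DOS}, so it is natural to ask what the cone does determine.

Ozuch \cite{Oz} approached cones through Perelman's functionals. He showed that the entropy $\nu^{C(N)}$ of the cone over a closed manifold $N^n$ is finite if $\lambda^N>n-1$, and is $-\infty$ if $\lambda^N<n-1$. (His statement about $\lambda^N=n-1$ is not used here.) He also constructed a type III flow coming out of $C(N)$ under three assumptions: $N\times\RR^2$ has positive isotropic curvature, $N$ is $C^0$-close to the unit sphere, and $R^N$ is almost bounded below by $n(n-1)$.

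Expanding solitons are known to come out of positively curved cones \cite{SS,De,CLP,CLL}, of cones $C^0$-close to the flat one \cite{KL}, and of cones over $\SS^3$ with nonnegative scalar curvature \cite{BC}. The uniqueness theorems of \cite{De,KL,CLL,FLS} hold within classes of flows defined by curvature bounds or by smallness conditions. Bamler and Chen \cite[Lemma 4.21]{BC} proved that an expanding soliton has the entropy of its cone when both have nonnegative scalar curvature. This is the only step of their degree theory in which that sign is essential.

We extend this equality of entropies from solitons to all flows, and remove the sign condition. We then prove existence and uniqueness under an entropy assumption alone.

\subsection{Definitions}

Throughout, $(N,h)$ is closed and connected, of dimension $n\geq2$, and $m=n+1$. The cone $C(N)$ is $U=(0,\infty)\times N$ with the metric $g^C=dr^2+r^2h$.

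\begin{defn}\label{def}
A Ricci flow $(M^m,g_t)_{t\in(0,\bar t\,]}$ \emph{comes out of $C(N)$} if:
\begin{itemize}
\item $M$ is connected, each $g_t$ is complete, and the curvature is bounded on $M\times[s,\bar t\,]$ for each $s>0$;
\item $M$ contains $U$ as an open subset, and $g_t\to g^C$ in $C^\infty_{loc}(U)$ as $t\to0$.
\end{itemize}
\end{defn}

Nothing is assumed on $M\setminus U$, or on the growth of the curvature as $t\to0$.

On an $m$-manifold, put
\[
\F(v,g)=\int 4|\nabla v|^2+Rv^2,\qquad
\W(v,g,\tau)=\tau\F(v,g)-\int v^2\log v^2-\Big(m+\frac m2\log4\pi\tau\Big)\int v^2 .
\]
The infima of $\F$ and $\W$ over $v\in C_c^\infty$ with $\int v^2=1$ are $\lambda(g)$ and $\mu(g,\tau)$, and $\nu(g)=\inf_{\tau>0}\mu(g,\tau)\leq0$. A superscript indicates the manifold. We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$.

\subsection{Statement of the results}

\subsubsection{The entropy of a flow coming out of a cone}

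\begin{thm}\label{A}
Assume that $n\geq3$, or that $n=2$ and $\lambda^N\notin[1,\frac54]$. Then every Ricci flow coming out of $C(N)$ satisfies
\[
\nu(g_t)=\nu^{C(N)}\qquad\text{for all }t>0 .
\]
\end{thm}

The finiteness criterion of \cite{Oz} therefore passes from the cone to all its flows. In particular, if $\lambda^N>\max(n-1,\frac54)$, these flows are noncollapsed with a constant that depends only on the cone.

\subsubsection{Existence and uniqueness for almost Euclidean cones}

\begin{thm}\label{B}
For every $n\geq2$ there is $\epsilon_n>0$ such that the following hold whenever $\nu^{C(N)}>-\epsilon_n$.
\begin{enumerate}
\item There is a Ricci flow coming out of $C(N)$, defined for all $t>0$.
\item It is a gradient expanding soliton of type III, with $\nu(g_t)=\nu^{C(N)}$. Its underlying manifold is $U$ plus one point and is diffeomorphic to $\RR^{n+1}$. The link $N$ is diffeomorphic to the standard sphere.
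\item Every flow coming out of $C(N)$ coincides with it, up to a diffeomorphism that is the identity on $U$.
\end{enumerate}
\end{thm}

Being asymptotically conical and self-similar, this flow also converges to the cone in the pointed Gromov--Hausdorff sense as $t\to0$. The last two assumptions of Ozuch's construction already force $\nu^{C(N)}$ to be close to $0$ (see \cite[Section 2.3 and Appendix A.4]{Oz}), so Theorem \ref{B} contains his result. For mean curvature flow, self-expanders of cones with small entropy are unique by a theorem of Yao (see \cite{Do}).

\subsubsection{Scope of the hypothesis}

\begin{prop}\label{C}
Let $n\geq4$.
\begin{enumerate}
\item There are metrics $h$ on $\SS^n$, with $\nu^{C(N)}$ arbitrarily close to $0$, for which one ball of radius $2$ covers the whole link.
\item For a sufficiently long circle, $N=\SS^{n-1}\times\SS^1$ satisfies $\nu^{C(N)}\geq\frac n2\log\big(1-\frac2{(n-2)^2}\big)$.
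\end{enumerate}
\end{prop}

By the first item, Theorem \ref{B} applies to links that are not close to the unit sphere in any coordinates, and so lie outside the scope of \cite{KL}. By the second, $\epsilon_n=O(1/n)$ necessarily: Theorem \ref{B} is false with a dimension-free constant.

\begin{rem}
Two questions are left open. We do not know whether Theorem \ref{A} holds for $n=2$ and $1\leq\lambda^N\leq\frac54$. We also do not determine the best value of $\epsilon_n$.
\end{rem}

\subsection{Background on Perelman's functionals}

We use two known facts about complete flows with bounded curvature.

\paragraph{Monotonicity \cite{Pe,CTY,HP}.}
Let $\Box^*u=0$ with $u_{t_1}=v^2$, where $v\in C^\infty_c$ and $\int v^2=1$. Then $\int u_t=1$, and both $\F(\sqrt{u_t},g_t)$ and $\W(\sqrt{u_t},g_t,\tau+t_1-t)$ are nondecreasing in $t$. If instead $u=(4\pi\tau)^{-m/2}e^{-f}$ is a conjugate heat kernel based at time $t_1$, with $\tau=t_1-t$, then
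\begin{equation}\label{kernel}
\int_0^{t_1}\!\!\int 2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u\,dv\,dt=-\W(\sqrt{u_0},g_0,t_1).
\end{equation}

\paragraph{Pseudolocality \cite{Pe}, \cite[Section 3]{Oz}, \cite[Theorem 1.2]{Wa}.}
For each $\delta>0$ there is $\eta(\delta,m)>0$ with the following property. If $g_0$ is complete with bounded curvature and $\mu(g_0,\tau)\geq-\eta$ for all $\tau\leq t_0$, then its flow exists on $[0,t_0]$ and
\begin{equation}\label{pseudo}
|\Rm|\leq\delta/t,\qquad \mathrm{inj}\geq\sqrt t/\delta .
\end{equation}
Shi's estimates then give $|\nabla^k\Rm|\leq C_k\delta\,t^{-1-k/2}$.

\paragraph{Splitting a test function.}
If $\chi_1^2+\chi_2^2=1$, direct expansion gives
\begin{equation}\label{split}
\W(v)=\sum_j\W(\chi_jv)+\sum_j\int\big(\chi_j^2\log\chi_j^2-4\tau|\nabla\chi_j|^2\big)v^2 .
\end{equation}
Suppose that $\int v^2=1$. Let $p_j=\int\chi_j^2v^2$, and let $\mu_j$ be a lower bound for $\W$ on normalized functions supported in $\operatorname{supp}\chi_j$. Then $\W(\chi_jv)\geq p_j\mu_j-p_j\log p_j$, and Jensen's inequality yields
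\begin{equation}\label{split2}
\W(v)\geq p_1\mu_1+p_2\mu_2-4\tau\sum_j\int|\nabla\chi_j|^2v^2 .
\end{equation}

\subsection{Warped products and cones}

The next formula is a variant of the separation of variables in \cite{Oz}. Consider $g_Y+a^2g_F$ on $Y\times F$, where $F$ is closed of dimension $l$ and $a>0$ is a function on $Y$. Write a test function as $w=a^{-l/2}v(y)\phi_y$, with $\int_F\phi_y^2=1$. Then
\begin{equation}\label{warp}
\W(w,\tau)\geq\W^Y(v,\tau)+\int_Y\Big[\W^F\big(\phi_y,\tau/a^2\big)-l\tau|\nabla\log a|^2\Big]v^2,
\end{equation}
with equality when $\phi_y$ does not depend on $y$.

Indeed, the scalar curvature is $R_Y+a^{-2}R_F-2l\Delta a/a-l(l-1)|\nabla\log a|^2$. Integrating by parts the factor $a^{-l/2}$ in the gradient term adds the potential $2l\Delta a/a+l(l-2)|\nabla\log a|^2$. The only discarded term is $4\tau\int v^2\|\nabla^Y\phi_y\|_{L^2(F)}^2$.

\begin{lem}\label{link}
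\begin{enumerate}
\item There is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$, depending only on $n$, such that $\omega(0^+)=0$ and $\mu^N(s)\geq\nu^{C(N)}-\omega(s)$.
\item If $n=2$ and $\nu^{C(N)}>-0.08$, then $\lambda^N>\frac54$.
\end{enumerate}
\end{lem}

The proof is in the appendix. By the second item, Theorem \ref{A} applies to every cone considered in Theorem \ref{B}.

\section{The entropy of a flow coming out of a cone}

The monotonicity of $\W$ cannot be applied directly down to $t=0$, because a conjugate heat flow might concentrate at the tip, where the geometry is unknown. We exclude this with a barrier. In this section, $(M,g_t)$ comes out of $C(N)$, and constants may depend on $(N,h)$ and $\bar t$.

\subsection{The flow away from the tip}

\begin{lem}\label{region}
We have $R\geq-\frac m{2t}$. There is $\Lambda$ such that, on $\{r\geq\Lambda\sqrt t\}$, we have $\frac12g^C\leq g_t\leq2g^C$ and
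\begin{equation}\label{far}
|\partial_t^j\nabla^kg_t|\leq C_{j,k}\,r^{-2j-k},
\end{equation}
where norms and derivatives are those of $g^C$.
\end{lem}

\begin{proof}
The first bound is the maximum principle, applied from times $s\to0$. For the second we use Lu's form of pseudolocality \cite{Lu}: on a complete flow with bounded curvature, scale-invariant curvature and volume bounds on an initial ball of radius $r$ give $|\Rm|\leq Cr^{-2}$ near its center for a time $cr^2$. Apply it from times $s\to0$ at each point of $U$. Shi's local estimates, with initial bounds on the derivatives, then give \eqref{far}.
\end{proof}

Each set $\{r\geq\sigma\}$ is complete for $g_t$ when $t$ is small, and hence is closed in $M$. We can therefore extend $r$ continuously by $0$ on $M\setminus U$.

\subsection{A barrier for the conjugate heat equation}

Assume in this subsection that
\begin{equation}\label{range}
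\lambda^N\geq n-1\ \text{ if }n\geq3,\qquad \lambda^N>\tfrac54\ \text{ if }n=2 .
\end{equation}
For a function $L$, let
\[
P(L)=R-2\Delta L-|\nabla L|^2=e^{-L/2}(-4\Delta+R)e^{L/2}
\]
be Perelman's weighted scalar curvature. Let $\phi>0$ be the first eigenfunction of $-4\Delta_h+R_h$, and define $L_0$ on the cone by $e^{L_0/2}=r^{-\alpha/2}b(r)\phi$. Then
\[
P(L_0)=\frac{\lambda^N-(n-1)-(\alpha-n+1)^2}{r^2}-\frac4b\Big(b''+\frac{n-\alpha}rb'\Big).
\]
\begin{itemize}
\item If $n\geq3$, take $\alpha=n-1$ and $b>0$ smooth, with $b=|\log r|^{1/2}$ near $0$ and $b=1$ for $r\geq1$. Near $0$, the term involving $b$ contributes $(r\log r)^{-2}$.
\item If $n=2$, take $b=1$ and $\alpha\in(\frac32,2)$ with $(\alpha-1)^2<\lambda^N-1$.
\end{itemize}
In both cases $P(L_0)\geq-K$ for some $K>0$, and $|\nabla L_0|\leq C/r$. Moreover, as $r\to0$,
\begin{equation}\label{L0}
P(L_0)\geq c(r\log r)^{-2},\qquad e^{L_0}\leq Cr^{1-m},\qquad L_0+\tfrac m2\log r\to+\infty .
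\end{equation}

\begin{prop}\label{barrier}
After enlarging $\Lambda$, there are $r_1,c>0$ and a locally Lipschitz function $L$ on $M\times(0,\bar t\,]$ such that:
\begin{enumerate}
\item[(a)] $\Box^*e^{L-Kt/2}\geq0$ in the weak sense;
\item[(b)] for all $w\in H^1(M,g_t)$,
\[
\F(w,g_t)\geq-K\int w^2+c\int_{\{\Lambda\sqrt t\leq r\leq r_1\}}\frac{w^2}{(r\log r)^2};
\]
\item[(c)] $e^L\leq Cr^{1-m}$ on $\{\Lambda\sqrt t\leq r\leq1\}$, and $\int_{\{r\leq\sigma\}}e^Ldv_t\leq C\sigma$ for $\Lambda\sqrt t\leq\sigma\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Lott's steady version \cite{Lo} of Perelman's length, with $L_0$ as initial cost:
\[
L(x,t)=\inf_\gamma\mathcal A(\gamma),\qquad
\mathcal A(\gamma)=L_0(\gamma(0))+\frac12\int_0^t\big(R+|\gamma'|^2\big)ds .
\]
The infimum is over paths in $M$ with $\gamma(0)\in U$ and $\gamma(t)=x$.

\paragraph{1) Minimizers do not start at the tip.}
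Let $r_0=r(\gamma(0))$ and $t'=\min(t,r_0^2/4\Lambda^2)$. Let $t_*$ be the first time at which $\gamma$ leaves $\{r_0/2<r<2r_0\}$, or $t_*=t'$ if this does not happen before $t'$. Lemma \ref{region} gives
\[
\int_0^{t_*}R\geq-C,\qquad \int_{t_*}^tR\geq-\frac m2\log\frac t{t_*}.
\]
If $t_*<t'$, then also $\int_0^{t_*}|\gamma'|^2\geq cr_0^2/t_*$, which dominates $\log(r_0^2/t_*)$ up to an additive constant. In all cases,
\[
\mathcal A(\gamma)\geq L_0(\gamma(0))-\frac m4\log_+\frac t{r_0^2}-C+\frac14\int_0^t|\gamma'|^2 .
\]
By \eqref{L0}, the right side tends to $+\infty$ as $r_0\to0$. For $x$ in a compact set, it also tends to $+\infty$ as $r_0\to\infty$, since the last term is then at least $cr_0^2/t$.

Paths of bounded action thus start in a compact subset of $U$ and have bounded energy. They remain in a compact subset of $U$ for a definite time, and in a compact subset of $M$ afterwards. So minimizers exist, and they satisfy
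\begin{equation}\label{EL}
\gamma'(0)=\nabla L_0,\qquad \nabla_s\gamma'=\tfrac12\nabla R+2\Ric(\gamma').
\end{equation}

The usual regularity theory of distance functions now applies. The function $L$ is locally Lipschitz, and locally semiconcave in $x$. For each $t$ and almost every $x$, the minimizer is unique and nonfocal. The function $L$ is smooth along such a minimizer, with $\gamma'=\nabla L$ and $2\partial_tL=R-|\nabla L|^2$.

\paragraph{2) Evolution along minimizers.}
Let $D=\partial_t+\nabla_{\nabla L}$ and $P=P(L)$. The Bochner formula gives
\begin{align*}
D\Delta L&=\tfrac12\Delta R-|\nabla^2L|^2-\Ric(\nabla L,\nabla L)+2\langle\Ric,\nabla^2L\rangle,\\
D|\nabla L|^2&=2\Ric(\nabla L,\nabla L)+\langle\nabla R,\nabla L\rangle,\\
DR&=\Delta R+2|\Ric|^2+\langle\nabla R,\nabla L\rangle .
\end{align*}
Hence $DP=2|\Ric-\nabla^2L|^2\geq0$, and therefore
\begin{equation}\label{Pbound}
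P(x,t)\geq P(L_0)(\gamma(0))\geq-K .
\end{equation}
Let $J$ be the Jacobian of $\gamma(0)\mapsto\gamma(t)$ with respect to $dv^C$ and $dv_t$. We have $D\log J=\Delta L-R$ and $DL=\frac12(R+|\nabla L|^2)$, so that
\begin{equation}\label{jac}
D\log(Je^L)=-\tfrac12P,\qquad \Box^*e^L=\tfrac12Pe^L .
\end{equation}
By semiconcavity, the singular part of $\Delta L$ is nonpositive. This proves (a), and shows that $(-4\Delta+R)e^{L/2}\geq Pe^{L/2}$ weakly. Testing the latter against $w^2e^{-L/2}$ gives $\F(w,g_t)\geq\int Pw^2$.

\paragraph{3) Locating the starting point.}
By \eqref{EL} and \eqref{far}, we have $|\gamma'|\leq C/r_0$ for $s\leq cr_0^2$. After enlarging $\Lambda$, it follows that $r(\gamma(s))\geq r_0/2$ for $s\leq r_0^2/\Lambda^2$. So if $\sigma\geq\Lambda\sqrt t$, a minimizer ending at time $t$ in $\{r\leq\sigma\}$ starts in $\{r\leq2\sigma\}$.

Together with \eqref{Pbound} and \eqref{L0}, this gives $P\geq c(r\log r)^{-2}$ on $\{\Lambda\sqrt t\leq r\leq r_1\}$, which proves (b). Together with \eqref{jac}, it gives
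\[
\int_{\{r\leq\sigma\}}e^Ldv_t\leq e^{Kt/2}\int_{\{0<r\leq2\sigma\}}e^{L_0}dv^C\leq C\sigma .
\]
Finally, constant paths show that $L\leq L_0+C$ on $\{r\geq\Lambda\sqrt t\}$.
\end{proof}

\begin{cor}\label{mass}
Assume \eqref{range}. Let $\Box^*u=0$ with $u_{t_1}=v^2$ and $v\in C_c^\infty(M)$. Then, for small $s$,
\[
u_s\leq Cs^{-m/2},\qquad u_s\leq Cr^{1-m}\ \text{ on }\{\Lambda\sqrt s\leq r\leq1\},\qquad \int_{\{r\leq\Lambda\sqrt s\}}u_s\leq C\sqrt s,
\]
with $C$ independent of $s$.
\end{cor}

\begin{proof}
The first bound follows from $R\geq-m/2t$. The solution $u$ is the increasing limit of Dirichlet solutions on compact domains. By (a) and the maximum principle, all of these are bounded by the same multiple of $e^L$. Now use (c).
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Dilating a test function on the cone towards infinity, and using \eqref{far}, gives $\nu(g_t)\leq\nu^{C(N)}$, as in \cite{Oz}. For the reverse inequality we may assume $\nu^{C(N)}>-\infty$. Then $\lambda^N\geq n-1$, so \eqref{range} holds.

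Fix $t_1,\tau>0$ and a normalized $v\in C_c^\infty(M)$. Let $u$ be as in Corollary \ref{mass}, and put $\tau_s=\tau+t_1-s$. By monotonicity,
\[
\W(v,g_{t_1},\tau)\geq\W(\sqrt{u_s},g_s,\tau_s),\qquad \F(\sqrt{u_s},g_s)\leq\F(v,g_{t_1}).
\]
By (b), the integral of $u_s(r\log r)^{-2}$ over $\{\Lambda\sqrt s\leq r\leq r_1\}$ is bounded independently of $s$.

Fix $\theta\in(0,r_1)$. Choose sufficiently many disjoint annuli $\{\sigma^2<r<\sigma\}$ with $\sigma<\theta$. Along a sequence $s\to0$, one of them carries at most $\theta$ of this integral. Take $\chi_1^2+\chi_2^2=1$ with
\[
\chi_1=0\text{ on }\{r\leq\sigma^2\},\qquad \chi_2=0\text{ on }\{r\geq\sigma\},\qquad |\nabla\chi_j|\leq C|r\log r|^{-1}.
\]
We estimate the terms of \eqref{split} for $\sqrt{u_s}$.

The last sum is at least $-C\theta-\int_{\{r\leq\sigma\}}u_s$. By (b),
\[
\W(\chi_2\sqrt{u_s})\geq-C\int_{\{r\leq\sigma\}}u_s(1+\log_+u_s).
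\]
By Corollary \ref{mass}, this last integral is at most $C\sqrt s|\log s|+C\sigma|\log\sigma|$.

On $\{r\geq\sigma^2\}$, the metrics $g_s$ converge to $g^C$ uniformly with their derivatives, and the curvature is bounded. For a normalized $w$ supported there, $\tilde w=w(dv_s/dv^C)^{1/2}$ therefore satisfies
\[
\W(w,g_s,\tau_s)\geq\W\big(\tilde w,g^C,(1-o(1))\tau_s\big)-o(1)\geq\nu^{C(N)}-o(1),
\]
uniformly in $w$. Since $\nu^{C(N)}\leq0$ and $\int\chi_1^2u_s\leq1$, we get $\W(\chi_1\sqrt{u_s})\geq\nu^{C(N)}-o(1)$.

Letting $s\to0$ and then $\theta\to0$ gives $\W(v,g_{t_1},\tau)\geq\nu^{C(N)}$. \qed

\section{Type III flows with small curvature}

\subsection{The soliton tensor}

Let $\Box q=0$ along a Ricci flow, and set
\[
E=t\Ric+\tfrac12g-\nabla^2q .
\]
Both $\nabla^2q$ and $t\Ric+\frac12g$ solve the Lichnerowicz heat equation, a fact also used in \cite{CLP}. Hence
\begin{equation}\label{E}
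\Box|E|\leq C_m|\Rm||E| .
\end{equation}
If $E=0$, the flow is a gradient expanding soliton with potential $q/t$.

We will use the following barrier twice. Suppose that the flow is complete, that $q\geq t$, and that $\nabla^2q\leq\frac58g$. Following the geodesic in the direction $-\nabla q$ gives $|\nabla q|^2\leq\frac54(q-t)$. So $B=t^{3/4}/q$ satisfies
\begin{equation}\label{Bar}
\Box B=\Big(\frac3{4t}-\frac{2|\nabla q|^2}{q^2}\Big)B\geq\frac B{8t}.
\end{equation}

\subsection{Flows with small curvature are solitons}

\begin{prop}\label{soliton}
Assume \eqref{range}. Let $(M,g_t)$ come out of $C(N)$ with $|\Rm|\leq\delta/t$, where $\delta$ is small depending on $m$. Then there is a solution of $\Box q=0$ with $E=0$. It satisfies
\begin{equation}\label{q}
\nabla q=\tfrac12r\partial_r,\qquad q=\tfrac14r^2+\big(\tfrac m2+O(\delta)\big)t\qquad\text{on }U.
\end{equation}
Moreover, $M=U\cup\{o\}$ is diffeomorphic to $\RR^m$, and $N$ is diffeomorphic to $\SS^n$.
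\end{prop}

\begin{proof}
Let $\chi$ be a cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $q^s$ solve the heat equation for $t\geq s$, starting from $\frac14r^2\chi(r/\Lambda\sqrt s)$. By \eqref{far}, its tensor $E^s$ satisfies $|E^s|\leq C\min(1,s/r^2)$ at time $s$. For $u$ as in Corollary \ref{mass}, \eqref{E} gives
\[
\int|E^s|v^2dv_{t_1}\leq\Big(\frac{t_1}s\Big)^{C_m\delta}\int|E^s|u_s\,dv_s\leq Cs^{1/2-C_m\delta}\longrightarrow0 .
\]
For small $t$, the functions $q^s\geq0$ lie below a fixed supersolution $C(1+r^2\chi(r))+C't$. By parabolic regularity, a subsequence converges to a solution $q$ with $E=0$ and with initial value $r^2/4$ on $U$.

The equation $E=0$ gives $\Delta q=tR+\frac m2$ and $2\Ric(\nabla q)=-t\nabla R$. Hence $\partial_t(\nabla q)=2\Ric(\nabla q)+\nabla\Delta q=0$ and $\partial_tq=\frac m2+O(\delta)$. This proves \eqref{q}.

Since $\nabla^2q=\frac12g+O(\delta)$, the function $q$ is proper and has a single critical point $o$, which is a nondegenerate minimum. Thus $M\cong\RR^m$, and the space of orbits of $\nabla q$ in $M\setminus\{o\}$ is the standard sphere. By \eqref{q}, $U$ is a union of orbits, and these form an open and compact subset diffeomorphic to $N$. By connectedness, this subset is the whole sphere.
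\end{proof}

\subsection{Approximate solitons generate type III flows}

\begin{lem}\label{approx}
There is $\delta_0(m)>0$ with the following property. Let $(M,g_1)$ be complete and connected with $|\Rm|\leq\delta_0$, and let $q_1$ be a smooth function with
\[
\min q_1=1,\qquad |\Ric+\tfrac12g_1-\nabla^2q_1|\leq\delta_0/q_1 .
\]
Then the Ricci flow starting from $g_1$ at time $1$ is immortal, and $|\Rm|\leq C_m\delta_0/t$. If $g_1$ has an end smoothly asymptotic to $C(N)$, then some immortal flow comes out of $C(N)$.
\end{lem}

\begin{proof}
Evolve $q$ by the heat equation. Fix a small $\delta_1(m)$, and consider the maximal time interval on which $t|\Rm|+|E|\leq\delta_1$. There we have $\nabla^2q\leq\frac58g$ and $\partial_tq=\Delta q\geq1$, so $q\geq t$. By \eqref{E} and \eqref{Bar},
\[
|E|\leq\delta_0B\leq\delta_0t^{-1/4}.
\]
For $t\geq2$, interior estimates give $t|\nabla^2E|\leq C\delta_0t^{-1/4}$.

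Let $\psi_t$ be the flow of $\nabla q/t$, and put $\tilde g=t^{-1}\psi_t^*g_t$. Then $t\partial_t\tilde g=-2t^{-1}\psi_t^*E$. So $|\Rm_{\tilde g}|$ changes by at most $C\delta_0\int_2^\infty t^{-5/4}dt$ after time $2$. On $[1,2]$ we have $|\Rm|\leq2\delta_0$ by the doubling time estimate. Hence $t|\Rm|\leq C\delta_0$. If $\delta_0\ll\delta_1$, the interval is therefore $[1,\infty)$.

The last statement is the blow-down argument of \cite{LZ,Oz}. The flows $j^{-1}g_{jt}$ satisfy $|\Rm|\leq C/t$. After dilating the end, their initial metrics converge smoothly on $U$ to $g^C$. The proof of Lemma \ref{region} then gives \eqref{far} on compact subsets of $U$, uniformly for large $j$. Hamilton's compactness theorem, with base points in $\{r=\Lambda\}$ at time $1$, gives a complete limit flow on $(0,\infty)$. The inclusions of $U$ subconverge to an open embedding, on which the limit has initial value $g^C$ by \eqref{far}.
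\end{proof}

\section{Constructing a flow coming out of an almost Euclidean cone}

\begin{prop}\label{exist}
If $\nu^{C(N)}>-\epsilon$ with $\epsilon$ small depending on $n$, then some immortal flow comes out of $C(N)$.
\end{prop}

We have no control on the link in any norm, so we cannot smooth the tip directly. Instead, we replace the tip by a cylindrical end and run the flow for a short time. An annulus then becomes so nearly Euclidean that it can be filled with a flat ball. All constants in this section depend only on $n$.

\subsection{An auxiliary flow}

Let $X=\RR\times N$ with $g_0=d\rho^2+a(\rho)^2h$, where $a=1$ for $\rho\leq0$, $a=\rho$ for $\rho\geq2$, and $0\leq a'\leq1$. By \eqref{warp}, the Euclidean logarithmic Sobolev inequality and Lemma \ref{link},
\begin{equation}\label{muX}
\mu^X(\tau)\geq-\epsilon-\omega(\tau)-n\tau .
\end{equation}
Fix a small $\delta=\delta(n)\leq\delta_0$. If $\epsilon$ is small, the flow $g_t$ on $X$ exists and satisfies \eqref{pseudo} up to a time $t_0(n)$.

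We will work at one small time $t$, and assume that $\epsilon\leq e^{-1/t}$. We write $O(t^\infty)$ for a quantity bounded by $C_kt^k$ for every $k$.

Let $\hat\rho$ and $q$ be the solutions of the heat equation with initial values $\rho$ and $a^2/4$. The maximum principle gives
\[
|\nabla\hat\rho|\leq1,\qquad |\nabla q|^2\leq q\leq1+\tfrac14(\hat\rho_+^2+2t).
\]
Interior estimates give $|\nabla^2\hat\rho|\leq Ct^{-1/2}$ and $|\nabla^2q|\leq C(1+\hat\rho_+)t^{-1/2}$. Integrating in time,
\[
|\hat\rho-\rho|\leq C\sqrt t,\qquad |q-a^2/4|\leq C(1+\rho_+)\sqrt t .
\]

\begin{lem}\label{Esmall}
For every $k\geq2$ and all small $t$, we have $|E|\leq C_kt^k\rho^{-2k-1}$ on $\{\rho\geq6\}$.
\end{lem}

\begin{proof}
At time $0$, $E$ is bounded and vanishes on $\{\rho\geq2\}$. Let $b^2=(2k+1)(2k+2)$, and consider $G=t^k(\hat\rho-3)^{-2k-1}$ on $\{\hat\rho-3\geq b\sqrt t\}$. On this set,
\[
\Box G\geq\frac{k-1}tG\geq C_m|\Rm|G .
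\]
On its lateral boundary, $G=b^{-2k-1}t^{-1/2}$ and $|E|\leq Ct^{-1/2}$. We conclude by \eqref{E} and the maximum principle.
\end{proof}

\subsection{The conical part becomes almost flat}

\begin{lem}\label{local}
Let $u$ be a conjugate heat flow whose value at a small time $t'$ is a probability measure supported in $\{\rho\geq5\}$. Then
\[
\W(\sqrt{u_0},g_0,\tau)\geq-\epsilon-C(\tau)e^{-1/4t'},
\]
where $C(\tau)$ is nondecreasing in $\tau$.
\end{lem}

\begin{proof}
We use Gaussian concentration, as in \cite{HN}. For $\xi>0$, the function $e^{-\xi\hat\rho+\xi^2s}$ is a supersolution of the heat equation in the time variable $s$. Since $\hat\rho\geq4$ on the support of $u_{t'}$, we get $\int e^{-\xi\rho}u_0\leq e^{-4\xi+\xi^2t'}$. Taking $\xi=1/2t'$ gives
\[
\int_{\{\rho\leq3\}}u_0\leq e^{-1/4t'}.
\]
Apply \eqref{split2} with $\chi_1$ supported in $\{\rho>2\}$ and $\chi_2$ supported in $\{\rho<3\}$. We may take $\mu_1=-\epsilon$, and $\mu_2$ is given by \eqref{muX}.
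\end{proof}

\begin{lem}\label{flat}
At time $t$, we have $|\Rm|=O(t^\infty)$ on $\{\rho\geq6\}$.
\end{lem}

\begin{proof}
We use differences of heat kernel potentials as almost linear functions, in the spirit of \cite{Ba}. Fix $x$ with $\rho(x)\geq6$, and rescale the flow so that $t$ becomes $1$. For $y$ in the closed unit ball about $x$, let $f_y$ be the potential of the conjugate heat kernel based at $(y,2)$, and put
\[
Z_y=\Ric+\nabla^2f_y-g/2\tau .
\]

As $\delta\to0$, the rescaled flows on $[\frac12,2]$ converge to the static Euclidean flow by \eqref{pseudo}. The kernels converge smoothly to Gaussians away from their poles \cite{CTY}. So, for our fixed small $\delta$, two things hold.
\begin{itemize}
\item All derivatives of $f_y$ are uniformly bounded on a fixed neighborhood of $(x,1)$.
\item There are points $y_1,\dots,y_m$ such that the vectors $2\nabla(f_{y_i}-f_x)$ form an almost orthonormal basis at $(x,1)$.
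\end{itemize}
By \eqref{kernel} and Lemma \ref{local}, the $L^2$ norm of $Z_y$ on this neighborhood is $O(t^\infty)$. By interpolation, $|\nabla Z_y|(x,1)=O(t^\infty)$.

Now $\nabla^2(f_{y_i}-f_x)=Z_{y_i}-Z_x$. The Ricci identity thus gives $\Rm(\cdot,\cdot)\nabla(f_{y_i}-f_x)=O(t^\infty)$ at $(x,1)$ for every $i$, and the lemma follows.
\end{proof}

By Lemmas \ref{Esmall} and \ref{flat}, we have $\nabla^2q=\frac12g+O(t^\infty)$ on $\{q\geq10\}$. Interpolating with the interior estimates shows that all derivatives of $\Rm$ and of $\nabla^2q-\frac12g$ are $O(t^\infty)$ on $\{12\leq q\leq K\}$, for any fixed $K$.

\subsection{Filling in the tip}

All quantities are now taken at time $t$.

\paragraph{1) A level set of $q$ is almost round.}
On $\{q\geq10\}$, the function $q$ is proper and its critical points are nondegenerate minima. Each of them would create a component of the sublevel sets which never merges with the others. Since $X$ is connected, there are none.

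So the gradient flow identifies $\{q\geq16\}$ with $\Sigma\times[0,\infty)$, where $\Sigma=\{q=16\}$. This set has one end, because $N$ is connected. Hence $\Sigma$ is connected.

Along gradient lines we have $d|\nabla q|^2/dq=1+O(t^\infty)$. Together with $|\nabla q|^2\leq q$, this shows that $\beta=2|\nabla q|$ lies in $[3,8]$ on $\Sigma$. By the Gauss equation, the sectional curvatures of $\Sigma$ are $\beta^{-2}+O(t^\infty)$, so Myers' theorem bounds its diameter. Since $\nabla^\Sigma\beta=O(t^\infty)$, we have $\beta=\beta_0+O(t^\infty)$ for a constant $\beta_0\in[3,8]$. These estimates also hold for all derivatives.

The normalized Ricci flow on the universal cover of $\Sigma$ converges exponentially and equivariantly to a round metric \cite{Ha,Hu}. In doing so, it moves the metric by $O(t^\infty)$ in each $C^k$ norm. Thus $\Sigma$ is $O(t^\infty)$-close to a space form $\beta_0\SS^n/\Gamma$.

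Define $s$ by $q=16+(s^2-\beta_0^2)/4$, and integrate $\nabla^2q=\frac12g+O(t^\infty)$ along gradient lines. For any fixed $K$, we obtain in each $C^k$ norm
\begin{equation}\label{annulus}
g_t=ds^2+s^2g_{\SS^n/\Gamma}+O(t^\infty)\qquad\text{for }\beta_0\leq s\leq K .
\end{equation}

\paragraph{2) The group $\Gamma$ is trivial.}
Cutting off a Gaussian gives a number $\tau$ and a normalized radial function $v\in C_c^\infty(\RR^m\setminus\bar B_8)$ with $\W(v,\tau)<0.1$. Both depend only on $n$. Choose $K$ so that $v$ is supported in $B_K$.

By \eqref{annulus}, the corresponding normalized function on $(X,g_t)$ has
\[
\W\leq0.1-\log|\Gamma|+O(t^\infty)(1+\log|\Gamma|).
\]
By monotonicity and Lemma \ref{local}, it also has $\W\geq-O(t^\infty)$. Hence $|\Gamma|=1$ when $t$ is small.

\paragraph{3) Gluing.}
Replace $\{q<16\}$ by a Euclidean ball of radius $\beta_0$, and interpolate the metrics on $\{\beta_0\leq s\leq\beta_0+1\}$. Extend $q$ by the same quadratic formula in $s$, and add a bounded constant to it so that $\min q=t$.

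The resulting manifold is complete and satisfies $|\Rm|\leq\delta_0/t$. On $\{s\leq\beta_0+1\}$ we have $E=O(t^\infty)$. Elsewhere, Lemma \ref{Esmall} gives $|E|\leq Ct^2/q$. So, once $t=t(n)$ is fixed small enough, $|E|\leq\delta_0t/q$ everywhere.

The end of this manifold is the conical end of $(X,g_t)$, which is smoothly asymptotic to $C(N)$ by the proof of Lemma \ref{region}. After rescaling by $1/t$, Lemma \ref{approx} applies. This proves Proposition \ref{exist}. \qed

\section{Uniqueness of the flow}

Let $\delta>0$ be small depending on $n$, and let $\nu^{C(N)}>-\epsilon_n$ with $\epsilon_n\leq\min(\eta(\delta,m),0.08)$. By Lemma \ref{link} and Theorem \ref{A}, every flow coming out of $C(N)$ has $\nu(g_s)=\nu^{C(N)}$. Pseudolocality, applied from times $s\to0$, shows that the flow extends to all $t>0$ and satisfies \eqref{pseudo}. Propositions \ref{exist} and \ref{soliton} now give the first two items of Theorem \ref{B}.

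For the third item, let $(M,g_t)$ and $(M',g'_t)$ be two such flows. By \eqref{q}, both are self-similar under the same dilations of $U$. Norms, derivatives and $q$ refer to $g$. Constants depend only on $n$.

\subsection{Closeness up to a universal distance from the tip}

On $U$, put
\[
H=g-g',\qquad A=\nabla-\nabla',\qquad S=\Rm-\Rm',\qquad \Omega_a=\{r^2\geq at\}.
\]
The quantity $d=|H|+\sqrt t|A|$ is invariant under parabolic dilations.

\begin{lem}\label{close}
There is $a_0(n)$ such that $d\leq C\sqrt\delta\,t/r^2$ on $\Omega_{a_0}$.
\end{lem}

\begin{proof}
The two flows have the same Taylor series at $t=0$. By \eqref{far}, $H$ and its derivatives therefore decay faster than any power of $t/r^2$, with constants depending on $h$. In particular, $d\leq\frac12$ on $\Omega_a$ for some $a$.

By continuity in $a$, it suffices to prove the following claim: if $a\geq a_0$ and $d\leq\frac12$ on $\Omega_a$, then $d\leq C\sqrt\delta\,at/r^2$ on $\Omega_a$, with $C$ independent of $a$.

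\paragraph{1) An energy estimate.}
On $\Omega_a$, Kotschwar's inequalities \cite[Section 1]{Ko} read
\begin{gather*}
|\partial_tH|\leq C|S|,\qquad |\partial_tA|\leq C\big(t^{-3/2}|H|+t^{-1}|A|+|\nabla S|\big),\\
|\Box S-\operatorname{div}V|\leq C\big(t^{-2}|H|+t^{-3/2}|A|+t^{-1}|S|\big),
\end{gather*}
for a tensor $V$ with $|V|\leq C(t^{-3/2}|H|+t^{-1}|A|)$. Set $e=|H|^2+t|A|^2+t^2|S|^2$. For a weight $w$ of polynomial growth supported in $\Omega_a$, integration by parts gives
\[
\frac d{dt}\int ew^2\leq\int\Big(\frac Ctew^2+Ce|\nabla w|^2+e\,\partial_tw^2-t^2|\nabla S|^2w^2\Big).
\]

Let $z=q/t$ and $k=\sqrt a$. Take $w=\chi(z/a)z^k$, where $\chi$ increases from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. By \eqref{q}, $w$ is supported in $\Omega_a$. On its support we have $\partial_tz\leq-z/2t$ and $|\nabla z|^2\leq2z/t$. Hence
\[
\partial_tw^2\leq-\frac ktw^2,\qquad |\nabla w|^2\leq\frac Ctw^2+\frac Ct(2a)^{2k}\mathbf 1_{\{z\leq2a\}} .
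\]
By self-similarity, $\int ew^2$ is proportional to $t^{m/2}$, so its derivative is nonnegative. At $t=1$, and for $a_0$ large, we obtain
\[
\int(e+|\nabla S|^2)w^2\leq C(2a)^{2k}\Vol\{z\leq2a\}\leq C(2a)^{2k}3^k .
\]
The last step uses $\{z\leq2a\}\subset B(o,4\sqrt a)$, the bound $|\Rm|\leq\delta$, and volume comparison.

On a unit ball whose center has $r^2\geq100a$, we have $z\geq r^2/5\geq20a$, where $r$ is evaluated at the center. The integral of $e+|\nabla S|^2$ over this ball is thus at most $C(5a/r^2)^k$.

\paragraph{2) Pointwise bounds.}
Let $S_1=\nabla\Rm-\nabla'\Rm'=\nabla S+A*\Rm'$. Since $d\leq\frac12$, the tensors $H$, $S$ and $S_1$ have bounded gradients on this ball. Their supremum is then at most $C(5a/r^2)^{k/(m+2)}$. This is at most $C(a/r^2)^2$ once $k\geq2(m+2)$.

The evolution equations of the metrics and connections give $|\partial_tH|+|\partial_tA|\leq C(|H|+|S|+|S_1|)$ at $t=1$. By \eqref{pseudo}, the left side is also at most $C\delta$ on all of $\Omega_a$. After rescaling,
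\[
t|\partial_tH|+t^{3/2}|\partial_tA|\leq C\min\big(\delta,(at/r^2)^2\big)\leq C\sqrt\delta\,\frac{at}{r^2}\qquad\text{on }\Omega_a .
\]
Integrate from time $0$ at a fixed point. The norms at times $t'<t$ differ by a factor of at most $(t/t')^{C\delta}$, so the integrals converge and give the claim.
\end{proof}

\subsection{End of the proof of Theorem \ref{B}}

\paragraph{1) Extending the identity across the tip.}
Work at time $1$, in normal coordinates centered at $o$ and $o'$. As $\delta\to0$, both metrics converge smoothly to the Euclidean one on balls of any fixed radius. By \eqref{q}, the function $r$ converges to $|x|$ in both charts.

By Lemma \ref{close}, the identity of $\{a_0\leq r^2\leq4a_0\}$, read in these charts, is $C^1$-close to a Euclidean isometry. Since it almost preserves $|x|$, it is close to an orthogonal map. Interpolating with this map gives a proper local diffeomorphism $M\to M'$, hence a diffeomorphism.

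After rescaling we obtain, for each $s>0$, a diffeomorphism $\Phi_s:M\to M'$ which is the identity on $\{r^2\geq4a_0s\}$ and satisfies
\[
|\Phi_s^*g'_s-g_s|^2\leq\theta\,s/q .
\]
Here $\theta\to0$ as $\delta\to0$.

\paragraph{2) The difference decays.}
For $t\geq s$, let $\hat g_t=g_t+\hat H_t$ be the Ricci--DeTurck flow with background $g_t$, starting from $\Phi_s^*g_s'$. As long as $|\hat H|$ is below a dimensional constant, this flow continues and satisfies
\[
(\partial_t-\hat g^{ij}\nabla_i\nabla_j)|\hat H|^2\leq C|\Rm||\hat H|^2 ;
\]
see \cite{DL} and \cite[Appendix A]{BK}. We have $q\geq t$ and $|\nabla^2B|\leq CB/t$. By \eqref{Bar},
\[
(\partial_t-\hat g^{ij}\nabla_i\nabla_j)B\geq\big(\tfrac18-C|\hat H|\big)B/t .
\]
For small $\delta$, the maximum principle therefore gives, for all $t\geq s$,
\[
|\hat H|^2\leq\theta s^{1/4}B\leq\theta(s/t)^{1/4}.
\]
Interior estimates then yield $|\nabla\hat H|\leq C(s/t)^{1/8}(t-s)^{-1/2}$.

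\paragraph{3) Letting $s$ tend to $0$.}
By uniqueness of complete flows with bounded curvature \cite{CZ}, we have $\hat g_t=\Phi_{s,t}^*g_t'$. Here $\Phi_{s,s}=\Phi_s$, and the diffeomorphisms $\Phi_{s,t}$ move with speed at most $C|\nabla\hat H|$.

Fix $t$ and let $s\to0$. The bi-Lipschitz constants of $\Phi_{s,t}:(M,g_t)\to(M',g'_t)$ tend to $1$. The $g'_t$-distance between $\Phi_{s,t}$ and $\Phi_s$ is at most
\[
C\int_s^t(t/t')^{C\delta}(s/t')^{1/8}(t'-s)^{-1/2}dt'\longrightarrow0 .
\]
So $\Phi_{s,t}$ converges to the identity on $U$. Since $U$ is dense, its identity map extends to an isometry $(M,g_t)\to(M',g_t')$ for every $t$. \qed

\appendix
\section{Proofs of the entropy computations}

\subsection{Proof of Lemma \ref{link}}

(1) Let $v\in C_c^\infty(0,\infty)$ be normalized, and write $\langle\cdot\rangle$ for averages with respect to $v^2dr$. Choose $\tau$ with $\tau\langle r^{-2}\rangle=s$. For any normalized $\phi$ on $N$, the equality case of \eqref{warp} gives
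\[
\nu^{C(N)}\leq\W^N(\phi,s)+\W^{\RR}(v,\tau)+\frac n2\big(\log\langle r^{-2}\rangle-\langle\log r^{-2}\rangle\big).
\]
For a fixed $v$, the last two terms are locally bounded in $s$. For $v=s^{-1/4}v_0((r-1)/\sqrt s)$, their sum tends to $\W^\RR(v_0,1)$ as $s\to0$. This limit is arbitrarily small when $v_0$ is a suitable cut-off Gaussian.

(2) If $\lambda^N<1$, then $\nu^{C(N)}=-\infty$. Suppose that $1\leq\lambda^N\leq\frac54$, and let $\phi$ be the normalized first eigenfunction. By Jensen's inequality and the Gauss--Bonnet theorem,
\[
-\int\phi^2\log\phi^2\leq\log\Vol(N)\leq\log(8\pi/\lambda^N).
\]
Take $w^2=r^{-1/2}e^{-r^2/4}\phi^2/(2^{3/2}\Gamma(\frac54))$. This function is normalized. It is a limit of admissible test functions because $\int w^2r^{-2}=1$ is finite, and it has $\F(w)=\lambda^N$. Optimizing in $\tau$ gives
\begin{align*}
\nu^{C(N)}&\leq\frac32\log\frac{\lambda^N}{6\pi e}-\int w^2\log w^2\\
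&\leq\frac12\log\lambda^N+\log\frac{32\pi\,\Gamma(\frac54)}{(6\pi e)^{3/2}}+\frac54+\frac{\Gamma'(\frac54)}{4\Gamma(\frac54)} .
\end{align*}
Since $\Gamma(\frac54)=0.9064\ldots$ and $(\Gamma'/\Gamma)(\frac54)=-0.2274\ldots$, the right side is less than $-0.08$. \qed

\subsection{Proof of Proposition \ref{C}}

We use two elementary facts. First, by \eqref{split2}, a circle of length $\ell$ satisfies $\mu(s)\geq-Cs/\ell^2$. Second, on $\RR^{j}$, let $x$ denote $k\geq3$ of the coordinates. Hardy's inequality in $x$ and the logarithmic Sobolev inequality give, for normalized $v$ and $0\leq\kappa<(k-2)^2$,
\begin{equation}\label{hardy}
\W(v,\tau)-\kappa\tau\int\frac{v^2}{|x|^2}\geq\frac j2\log\Big(1-\frac\kappa{(k-2)^2}\Big).
\end{equation}

(2) The cone over $\SS^{n-1}\times\SS^1$ is the warped product of $\RR^n\setminus\{0\}$ and $\SS^1$ with $a=|x|$. If the circle is long, then $\mu^{\SS^1}(s)\geq-s$. We conclude by \eqref{warp} and \eqref{hardy} with $\kappa=2$.

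(1) We shrink a circle by warping, following the idea of \cite{LNN}. On $\RR^{n-1}\times\RR^2$, with polar coordinates $(s,\vartheta)$ on $\RR^2$, consider the cone metric
\[
|dx|^2+ds^2+s^2b(y)^2d\vartheta^2,\qquad y=|x|/s .
\]
Fix a small $\theta>0$. Choose $b$ smooth, with $b=1$ for $y\geq\theta^2$, with $b=b_0$ near $0$, and with $0\leq yb'/b\leq\theta$. The constant $b_0>0$ can be taken arbitrarily small.

On $\{y<\theta\}$, both $1/(sb)$ and $|\nabla\log(sb)|$ are at most $C\theta/|x|$. So \eqref{warp} reduces $\W$ on this set to the flat base, with an error potential bounded by $C\theta^2\tau/|x|^2$. On $\{y>\theta^2\}$ the metric is Euclidean.

Apply \eqref{split2} with cutoffs depending on $\log y$, for which $|\nabla\chi_j|\leq C|\log\theta|^{-1}|x|^{-1}$. Absorb all error terms by applying \eqref{hardy} to each of the two pieces. This gives $\nu^{C(N)}\geq-C|\log\theta|^{-2}$, independently of $b_0$.

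In the link, the circle $\{x=0\}$ has length $2\pi b_0$, and every point lies within distance $\pi/2$ of it. For small $b_0$, a ball of radius $2$ centered on this circle covers the link. \qed

\end{document}
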